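\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vac}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Boundedness of strongly rational VOAs]{Boundedness of strongly rational vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
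Fix upper bounds for the central charge and for the number of irreducible modules. We prove that the strongly rational vertex operator algebras $V$ within these bounds have only finitely many characters, that $V/C_2(V)$ vanishes above a weight depending only on the bounds, and that these algebras are exactly the fibres of finitely many algebraic families. No unitarity or positivity is assumed. Thus H\"ohn's conjecture that every genus is finite holds up to deformation, and every genus has only finitely many rigid members. A holomorphic $V$ of central charge $c$ is shown to be strongly generated in weights at most $c/4$, with $V/C_2(V)$ zero above weight $3c/4$. The main tool is the twisted sector of $V\otimes V$ for the transposition, in which conformal weights are halved.
\end{abstract}

\maketitle

\section{Introduction}

There are only finitely many positive definite integral lattices of given rank and determinant. Reduction theory confines their Gram matrices to a bounded region, and integrality makes the matrices discrete. H\"ohn \cite{Ho} proposed an analogue for vertex operator algebras. The \emph{genus} of a strongly rational vertex operator algebra consists of those with the same central charge and an equivalent modular tensor category, and the conjecture is that every genus is finite (see also \cite{MR}). It includes the assertion that there are finitely many holomorphic vertex operator algebras of each central charge.

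The evidence comes from classifications. These cover, for example, the holomorphic algebras with $c\le16$ \cite{DM1}, those with $c=24$ and $V_1\ne0$ (see \cite{S}, \cite{EMS}), and the algebras with central charge and effective central charge one \cite{X}. Less is known in general. The rank of $V_1$ is at most the effective central charge \cite{DM2}. Each rational vertex operator algebra is finitely generated \cite{DZ}, but the proof gives no uniform bound. Modular invariance bounds the number of states in certain unitary theories of small central charge \cite{HS}, but for holomorphic algebras with $c=48$ it already allows $\dim V_2$ to be arbitrarily large. Partition functions of higher genus are studied in \cite{CC}, and $V/C_2(V)$ is computed in examples in \cite{GG}. To our knowledge it has remained open whether the dimensions of the weight spaces, or the weights of a set of generators, are bounded on an arbitrary genus.

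This paper solves that boundedness problem. Let $\mathfrak S(c_0,r)$ be the set of isomorphism classes of strongly rational vertex operator algebras with central charge at most $c_0$ and at most $r$ irreducible modules. Every genus lies in such a set. We show that its members have finitely many characters (Theorem \ref{characters}). Our main result, Theorem \ref{main}, says that they are the fibres of finitely many families over irreducible varieties, and that a single $N$ satisfies $V_n\subset C_2(V)$ for all of them and all $n>N$. For holomorphic algebras we obtain explicit bounds (Theorem \ref{holomorphic}).

We do not prove the remaining, discreteness, half of H\"ohn's conjecture. We show that only finitely many members of $\mathfrak S(c_0,r)$ are rigid, and that the conjecture is equivalent to the countability of the set of all strongly rational vertex operator algebras (Corollary \ref{rigid}).

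Two earlier ideas underlie the proof. The first is the construction of permutation twisted sectors by Barron, Dong and Mason \cite{BDM}. They make a $V$-module into a twisted $V\otimes V$-module by placing the two tensor factors at $\pm z^{1/2}$, using an operator $\Delta(z)$ built from the $L(n)$ with $n\ge0$. A vector of weight $w$ then acquires weight $w/2+c/16$, and the vacuum becomes a twist field $\sigma$. We use this halving of weights as a reduction step. The operator product of $\sigma$ with itself contains the identity. It follows that a vector of weight $w$ can be rebuilt, by a formula which does not depend on $V$, from pairs of vectors of total weight about $w/2$. The same operator product was used by Witten \cite{W} to study hyperelliptic partition functions.

The second idea is the Wronskian method of Mathur, Mukhi and Sen \cite{MMS}, which limits the order to which a four-point function can vanish. It makes the formula just mentioned finite. It also shows that products of two vectors of low weight are detected in bounded weight, and this bounds the characters.

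Section 2 develops the Wronskian estimates and Section 3 applies them to characters. The reduction step is proved in Section 4 and is made explicit for holomorphic algebras in Section 5. In Section 6 we show that all structure constants are polynomials in finitely many of them. Section 7 deduces the main theorem.

\section{Four-point functions}

A vertex operator algebra $V$ is \emph{strongly rational} if it is simple, of CFT type, self-dual, rational and $C_2$-cofinite. Here $C_2(V)$ is the span of the vectors $a_{(-2)}b$. We disregard $V=\C\vac$. The central charge and the lowest weights of the irreducible modules are rational \cite{DLM}, and the modules form a modular tensor category \cite{H2}. Up to equivalence, only finitely many modular tensor categories have at most $r$ simple objects \cite{BNRW}.

Let $\cC$ be such a category. Label its simple objects by $i,j,\dots$, with $0$ the unit and $i'$ the dual of $i$, and fix a basis of each $\Hom(i\otimes j,k)$. Let $d$ be the largest dimension of a space $\Hom(i_1\otimes i_2\otimes i_3,i_4)$. A \emph{marking} of $V$ by $\cC$ is a ribbon equivalence between $\cC$ and the category of $V$-modules. It provides irreducible modules $M^i$, with $M^0=V$, and bases $\cY_\alpha$ of the spaces of intertwining operators among them. We also fix nondegenerate invariant pairings $\la\ ,\ \ra$ of $M^{i'}$ with $M^i$. The projection onto weight $w$ is written $\pi_w$.

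At the points $p=0,1,\infty$ we use the coordinates $t=x$, $x-1$, $1/x$, respectively.

\begin{lem}\label{wronskian}
Let $E$ be a space of dimension $k\ge1$ of multivalued holomorphic functions on $\C\setminus\{0,1\}$, stable under monodromy. Suppose that near $p$ each member is a finite sum of terms $t^\lambda g(t)$, with $g$ holomorphic at $0$ and $\lambda\ge e_p$ real. Then
\[e_0+e_1+e_\infty\le (k-1)/2.\]
\end{lem}

\begin{proof}
The Wronskian of a basis is nonzero, and monodromy multiplies it by constants. Its order is at least $ke_p-\binom k2$ at $p=0,1$, and at least $ke_\infty+\binom k2$ at $\infty$. Its logarithmic derivative is rational, so its orders at all points of the sphere add up to zero. The orders at other points are nonnegative. Hence $k(e_0+e_1+e_\infty)\le\binom k2$.
\end{proof}

Let $m_1,m_2,m_3,m_4$ be vectors of weights $w_1,\dots,w_4$ in $M^{i_1},M^{i_2},M^{i_3},M^{i_4'}$. Their \emph{four-point function} consists of the three vectors of series
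\begin{align*}
F^0&=\la m_4,\cY_\alpha(m_3,1)\cY_\beta(m_2,x)m_1\ra,\\
F^1&=\la m_4,\cY_\alpha(\cY_\beta(m_2,x-1)m_3,1)m_1\ra,\\
F^\infty&=\la m_4,\cY_\alpha(m_2,x)\cY_\beta(m_3,1)m_1\ra,
\end{align*}
each indexed by the composable pairs $(\alpha,\beta)$. Each has at most $d$ components. By \cite{H1}, $F^p$ converges near $p$ and extends to a multivalued function on $\C\setminus\{0,1\}$. Along fixed paths the three extensions differ by invertible constant matrices. These are given by associativity and braiding, so they depend only on $\cC$. So do the local monodromies.

Replacing $\cY_\beta$ by $\pi_w\cY_\beta$ in a component of $F^0,F^1,F^\infty$ leaves a constant multiple of
\begin{equation}\label{exponents}
t^{w-w_1-w_2},\qquad t^{w-w_2-w_3},\qquad t^{w+w_2-w_4},
\end{equation}
respectively. We call the constant a \emph{coefficient of weight $w$}.

Two coefficients are known from the skew-symmetry and adjoint formulas of \cite{FHL}. If $i_2=i_1'$ and $i_4=i_3$, then $F^0$ has a component with intermediate module $V$. Its coefficient of weight $0$ is a nonzero multiple of
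\begin{equation}\label{vac0}
\la e^{L(1)}e^{\pi\ii L(0)}m_2,e^{L(1)}m_1\ra\,\la m_4,e^{L(-1)}m_3\ra .
\end{equation}
If $i_2=i_3'$ and $i_4=i_1$, the corresponding coefficient of $F^1$ is a nonzero multiple of
\begin{equation}\label{vac1}
\la e^{L(1)}e^{\pi\ii L(0)}m_2,e^{L(1)}m_3\ra\,\la m_4,m_1\ra .
\end{equation}

Fix the labels and the weights $w_1,\dots,w_4$, and choose real numbers $W_p$ with
\begin{equation}\label{cutoffs}
W_0+W_1+W_\infty>w_1+w_2+w_3+w_4+(d-1)/2.
\end{equation}
A coefficient of $F^p$ is \emph{low} if its weight is less than $W_p$.

\begin{lem}\label{vanishing}
Consider a linear combination of four-point functions with these labels and weights, possibly belonging to different algebras marked by $\cC$. If its low coefficients vanish, it is zero.
\end{lem}

\begin{proof}
Its components span a monodromy stable space of dimension at most $d$. By \eqref{exponents} and \eqref{cutoffs}, a nonzero such space would contradict Lemma \ref{wronskian}.
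\end{proof}

\begin{lem}\label{lower}
All weights of all $M^i$ are at least $-(d-1)/2$.
\end{lem}

\begin{proof}
Let $h$ be the least weight, attained in $M^i$. By \eqref{vac0} some vectors of weight $h$ in $M^i$ and $M^{i'}$ have a nonzero four-point function. It has no coefficients of weight less than $h$. Lemma \ref{vanishing} therefore gives $3h\le4h+(d-1)/2$.
\end{proof}

\begin{prop}\label{crossing}
Each coefficient of a four-point function is a linear combination of its low coefficients. The scalars may be chosen to depend only on $\cC$, the labels, the weights and the $W_p$, and not on $V$ or the vectors.
\end{prop}

\begin{proof}
Regard the coefficients as linear functionals on the span of all the four-point functions in Lemma \ref{vanishing}. The weights of $M^i$ are determined modulo $\Z$ by $\cC$ and are bounded below by Lemma \ref{lower}. So there are finitely many low functionals. Their common kernel is zero, and hence they span the dual space.
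\end{proof}

\section{The characters}

The character of $M^i$ is $\chi_i(\tau)=\sum_w(\dim M^i_w)q^{w-c/24}$, where $q=e^{2\pi\ii\tau}$. The vector $(\chi_i)$ is holomorphic on the upper half-plane and transforms under Zhu's representation $\rho$ of $SL_2(\Z)$ \cite{Z}.

\begin{lem}\label{linear}
Only finitely many pairs $(c,\rho)$ occur for algebras marked by $\cC$ with $c\le c_0$. Fix one pair, and put
\[B=c/24+r,\qquad D(V)=\sum_i\sum_{w\le B}\dim M^i_w .\]
Then each $\dim M^j_u$ is a linear function, independent of $V$, of the numbers $\dim M^i_w$ with $w\le B$. In particular $\dim M^j_u\le C_uD(V)$ with $C_u$ independent of $V$.
\end{lem}

\begin{proof}
Let $\mathsf S,\mathsf T$ be the images of the usual generators under $\rho$. The matrix $\mathsf S$ is proportional to the $S$-matrix of $\cC$, and its square is a permutation matrix \cite{H2}. So $\cC$ determines $\mathsf S$ up to sign. The matrix $\mathsf T$ is $e^{-2\pi\ii c/24}$ times the matrix of twists. The relation $(\mathsf{ST})^3=\mathsf S^2$ then confines $c$ to one class modulo $4$.

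Regard the characters as multivalued functions of the modular function $x=\lambda(\tau)=16q^{1/2}+\cdots$. The group $SL_2(\Z)$ permutes the cusps $x=0,1,\infty$ transitively. Suppose that a nonzero vector transforming under $\rho$ involves only powers $q^{w-c/24}$ with $w\ge b$. Lemma \ref{wronskian} gives
\[6(b-c/24)\le(r-1)/2.\]
With $b=-(d-1)/2$ this bounds $c$ from below, which proves the first assertion. The inequality fails for $b=B$. So on the span of the character vectors of all our algebras, the finitely many coefficients with $w\le B$ have no common kernel. The second assertion follows.
\end{proof}

\begin{thm}\label{characters}
Only finitely many character vectors $(\chi_i)$ occur for $V\in\mathfrak S(c_0,r)$.
\end{thm}

\begin{proof}
We may fix $\cC$, $c$ and $\rho$. Put $B'=4B+2d$, and let $w\le B$. We claim that the maps
\[m_2\otimes m_3\longmapsto\pi_u\cY_\beta(m_2,1)m_3\qquad(u<B',\ \text{all }\beta)\]
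have no common kernel on $M^{i'}_w\otimes M^i_w$.

Let $\sum m_2\otimes m_3$ be in the common kernel. Take a homogeneous $m_1\in M^i$ of weight at most $w$, take $m_4\in M^{i'}_w$, and form the corresponding sum of four-point functions. Choose $W_1=B'$ and $W_0=W_\infty=-(d-1)/2$. Then \eqref{cutoffs} holds and all low coefficients vanish. By Lemma \ref{vanishing} the sum of the expressions \eqref{vac0} is zero. The operators $e^{L(1)}$ and $e^{\pi\ii L(0)}$ are invertible on the subspaces of weight at most $w$. As $m_1$ and $m_4$ are arbitrary, $\sum m_2\otimes m_3=0$.

The claim and Lemma \ref{linear} give
\[(\dim M^i_w)^2\le d\sum_j\sum_{u<B'}\dim M^j_u\le C\,D(V),\]
with $C$ independent of $V$. Thus $D(V)$ is a sum of a bounded number of terms, each at most $\sqrt{C\,D(V)}$, and so it is bounded. The integers $\dim M^i_w$ with $w\le B$ therefore take finitely many values. They determine the characters by Lemma \ref{linear}.
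\end{proof}

\section{The twisted sector for $g=(1\,2)$}

Let $g$ interchange the factors of $V\otimes V$. The operator
\[\Delta(z)=\exp\Bigl(\sum_{n\ge1}a_nz^{-n/2}L(n)\Bigr)2^{-L(0)}z^{-L(0)/2}\]
of \cite{BDM} represents the change of coordinate $x\mapsto(z+x)^{1/2}-z^{1/2}$. The $a_n$ are universal rational numbers. On any module it satisfies the change of variable formula
\begin{equation}\label{conjugation}
\Delta(z)Y(a,x)\Delta(z)^{-1}=Y\bigl(\Delta(z+x)a,(z+x)^{1/2}-z^{1/2}\bigr).
\end{equation}
The main theorem of \cite{BDM} says that
\begin{equation}\label{twisted}
Y_g(a\otimes\vac,z)=Y(\Delta(z)a,z^{1/2})
\end{equation}
makes a $V$-module $M$ into a $g$-twisted $V\otimes V$-module $T(M)$, and that $T$ is an isomorphism of categories. The field of $\vac\otimes a$ is obtained by changing the sign of $z^{1/2}$. The Virasoro operators on $T(M)$ satisfy
\begin{equation}\label{halving}
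L_g(0)=\tfrac12L(0)+\tfrac c{16},\qquad L_g(\pm1)=\tfrac12L(\pm2).
\end{equation}
The contragredient of $T(M)$ is $T(M')$, with the same pairing. Indeed
\[\Delta(z^{-1})e^{zL(1)}(-z^{-2})^{L(0)}=e^{z^{1/2}L(1)}(-z^{-1})^{L(0)}\Delta(z)\]
on $V$, since both sides represent $x\mapsto(z+x)^{-1/2}-z^{-1/2}$.

The fixed point algebra $U=(V\otimes V)^g$ is strongly rational \cite{CM}, \cite{M2}. By \cite{M1}, the modules for the algebra $V\otimes V$ in the category of $U$-modules are the direct sums of untwisted and $g$-twisted modules, and their tensor product respects this $\Z/2\Z$-grading. Each irreducible $U$-module is therefore a summand of some $M^j\otimes M^k$ or of some $T(M^i)$. The latter has two irreducible summands $T(M^i)^0$ and $T(M^i)^1$, formed by the even and the odd levels of $M^i$. In particular the number of irreducible $U$-modules is bounded in terms of $r$.

Put $T^0=T(V)^0$, and let $\sigma\in T^0$ be the vacuum of $V$. The module $T^0$ is self-dual, and its lowest weight space is $\C\sigma$, of weight $c/16$.

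Let $\Delta_+$ be the value of $\Delta(z)$ at $z^{1/2}=1$, and let $\Delta_-=e^{\pi\ii L(0)}\Delta_+$, which corresponds to $z^{1/2}=-1$. For a $V$-intertwining operator $\cY$ of type $\binom{M^i}{M^j\,M^k}$ put
\begin{equation}\label{theta}
\Theta_\cY(m\otimes m')=e^{-L(-1)}\cY(\Delta_+m,2)\Delta_-m'.
\end{equation}
This element of the completion of $M^i$ describes $m$ at the point $1$ and $m'$ at the point $-1$. The next lemma is a case of the correspondence between twisted and untwisted intertwining operators in \cite{G} and \cite{DLXY}.

\begin{lem}\label{cover}
Let $\cX$ be a $U$-intertwining operator of type $\binom{T(M^i)}{M^j\otimes M^k\ \,T^0}$. There are $V$-intertwining operators $\cY,\tilde\cY$ such that
\[\cX(m\otimes m',1)\sigma=\Theta_\cY(m\otimes m')+\Theta_{\tilde\cY}(m'\otimes m).\]
\end{lem}

\begin{proof}
Induction from $U$ to $V\otimes V$ is a tensor functor, left adjoint to restriction \cite{CKM}. It takes $T^0$ to $T(V)$, and $M^j\otimes M^k$ to $(M^j\otimes M^k)\oplus(M^k\otimes M^j)$. Hence $\cX$ is a sum of two operators, one composed with the flip, which extend to $T(V)$ and are $V\otimes V$-linear in the sense of \cite{CKM}. So we may assume that $\cX$ is $V\otimes V$-linear. This means that for $b\in V\otimes V$, $f\in M^{i'}$ and $\phi=m\otimes m'$, the series
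\[\la f,Y_g(b,z)\cX(\phi,1)\sigma\ra,\quad\la f,\cX(Y(b,z-1)\phi,1)\sigma\ra,\quad\la f,\cX(\phi,1)Y_g(b,z)\sigma\ra\]
are expansions of branches of one function. When $gb=\pm b$, this function is single valued near $z=1$ and has monodromy $\pm1$ at infinity. For every $b$ it is therefore a rational function of $y=z^{1/2}$, with poles only at $0,\pm1,\infty$. Changing the sign of $y$ replaces $b$ by $gb$.

Take $b=\Delta(y^2)^{-1}a\otimes\vac$. By \eqref{twisted} the expansion at infinity is $\la f,Y(a,y)\cX(\phi,1)\sigma\ra$. There is no pole at $y=0$, because $\sigma$ is the vacuum. By \eqref{conjugation} the expansions at $y=1$ and $y=-1$ are obtained by applying
\[\Delta_+^{-1}Y(a,y-1)\Delta_+\ \text{ to }m,\qquad\Delta_-^{-1}Y(a,y+1)\Delta_-\ \text{ to }m',\]
or the same with $m$ and $m'$ interchanged, according to the convention for branches. In the first case the residue theorem says that
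\[m\otimes m'\longmapsto e^{L(-1)}\cX(\Delta_+^{-1}m\otimes\Delta_-^{-1}m',1)\sigma\]
is a $P(2)$-intertwining map for $V$. Such a map is the value at $2$ of an intertwining operator \cite{HL}, which gives $\Theta_\cY(m\otimes m')$. The second case gives $\Theta_{\tilde\cY}(m'\otimes m)$.
\end{proof}

Call a map from $M^j\otimes M^k$ to the completion of $M^i$ \emph{standard} if it has the form
\begin{equation}\label{standard}
m\otimes m'\longmapsto e^{L(-2)/2}e^{\pi\ii L(0)/2}\bigl(\Theta_\cY(m\otimes m')+\Theta_{\tilde\cY}(m'\otimes m)\bigr).
\end{equation}
Let $\cX$ now have type $\binom{T(M^i)}{T^0\ \,M^j\otimes M^k}$. Skew-symmetry, \eqref{halving} and Lemma \ref{cover} give a standard map $\Phi$ with
\begin{equation}\label{twistfield}
\cX(\sigma,1)\phi=e^{-\pi\ii\wt\phi}\,\Phi(\phi).
\end{equation}

Using \cite{BNRW} and Theorem \ref{characters}, we divide $\mathfrak S(c_0,r)$ into finitely many subsets $\cS$ of the following kind. The algebras $V\in\cS$ are marked by one category $\cC$ and have the same central charge and characters. The algebras $U$ are marked by one category, and the summands of $T(M^i)$ and $M^j\otimes M^k$ carry the same labels for all $V\in\cS$. The reduction step is uniform on such a set.

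\begin{prop}\label{reduction}
There is a constant $K\ge0$, depending only on $\cS$, with the following property. For each $i$ there are a finite list of pairs $(j_\nu,k_\nu)$, numbers $\gamma(\nu,u,w)$ independent of $V$, and for each $V\in\cS$ standard maps $\Phi_\nu$ on $M^{j_\nu}\otimes M^{k_\nu}$ and $\Psi_\nu$ on $M^{j_\nu'}\otimes M^{k_\nu'}$, such that
\begin{equation}\label{identity}
v=\sum_\nu\ \sum_{u<w/2+K}\gamma(\nu,u,w)\sum_\phi\la\Psi_\nu(\phi^*),v\ra\,\pi_w\Phi_\nu(\phi)
\end{equation}
for all $w$ and all $v\in M^i_w$. Here $\phi$ runs through a basis of $(M^{j_\nu}\otimes M^{k_\nu})_u$ and $\phi^*$ through the dual basis.
\end{prop}

\begin{proof}
Let $P$ be the summand of $T(M^i)$ containing $v$, and let $f\in M^{i'}_w\subset P'$. Consider the four-point function for $U$ of
\[m_1=v,\qquad m_2=m_3=\sigma,\qquad m_4=f.\]
By \eqref{halving} the four weights add up to $w+c/4$. Let $d_U$ be the constant $d$ for $U$. Take $W_1=-(d_U-1)/2$, so that $F^1$ has no low coefficients. Take $W_0=W_\infty=w/2+K$ with $K=|c|/8+d_U$. Then \eqref{cutoffs} holds.

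By \eqref{vac1} one coefficient of $F^1$ is $\kappa\la f,v\ra$, where $\kappa\ne0$ depends only on $V$ and $P$. Proposition \ref{crossing} expresses it, with scalars independent of $V$, through the numbers
\[\la f,\cX_\alpha(\sigma,1)\pi_u\cX_\beta(\sigma,1)v\ra,\qquad u<w/2+K,\]
where $\cX_\alpha,\cX_\beta$ are basis intertwining operators for $U$.

The intermediate module occurs in the product of two twisted modules, so it is a summand of some $M^j\otimes M^k$. Extend $\cX_\alpha$ by zero on a complement, and expand $\pi_u$ in the bases $\phi,\phi^*$. Since $L_g(1)\sigma=0$, we have $\la\phi^*,\cX_\beta(\sigma,1)v\ra=\la\cX_\beta^\dagger(\sigma,1)\phi^*,v\ra$ for a multiple $\cX_\beta^\dagger$ of the adjoint intertwining operator. Now apply \eqref{twistfield} to $\kappa^{-1}\cX_\alpha$ and to $\cX_\beta^\dagger$. This gives \eqref{identity}, with $\nu$ running through the triples $(P,\alpha,\beta)$.
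\end{proof}

\section{Holomorphic vertex operator algebras}

In this section $V$ is \emph{holomorphic}, that is, strongly rational with $V$ as its only irreducible module. Then $c$ is a positive multiple of $8$ \cite{Z}, \cite{DM1}. The algebra $U$ has four irreducible modules, all simple currents \cite{EMS}. Thus $d_U=1$, and all weights of $U$-modules are nonnegative. Every $V$-intertwining operator is a multiple of $Y$.

\begin{lem}\label{c2}
If $\wt a+\wt b<n$, then $\pi_n\Theta_Y(a\otimes b)\in C_2(V)$.
\end{lem}

\begin{proof}
The operators $\Delta_\pm$ do not raise weights. By \eqref{theta} the vector is a combination of vectors $L(-1)^ka'_{(l)}b'$ of weight $n$ with $\wt a'+\wt b'<n$. So $k\ge1$ or $l\le-2$, and in both cases the vector lies in $C_2(V)$.
\end{proof}

\begin{thm}\label{holomorphic}
Let $V$ be holomorphic of central charge $c$.

(1) $V_n\subset C_2(V)+L(-2)V$ for $n>c/4$. In particular $V$ is strongly generated in weights at most $c/4$.

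(2) $L(-2)^j\vac\in C_2(V)$ for $j>c/4$.

(3) $V_n\subset C_2(V)$ for $n>3c/4$.
\end{thm}

\begin{proof}
(1) Let $f\in V_n^*$ vanish on $C_2(V)+L(-2)V$, and let $v\in V_n$. Form the four-point function used in Proposition \ref{reduction}. By \eqref{standard}, \eqref{twistfield} and Lemma \ref{c2}, the coefficients of $F^0$ and $F^\infty$ of weight less than $n$ vanish. For $(W_0,W_1,W_\infty)=(n,0,n)$, condition \eqref{cutoffs} reads $2n>n+c/4$. Hence the function is zero, and $\la f,v\ra=0$ by \eqref{vac1}. Strong generation follows by induction on the weight.

(2) Let $f\in V_{2j}^*$ vanish on $C_2(V)$. Take $m_1=m_2=m_3=\sigma$ and $m_4=f$. The weights add up to $j+c/4$. By Lemmas \ref{cover} and \ref{c2}, the coefficients of $F^1$ of weight less than $2j$ vanish. Apply Lemma \ref{vanishing} with $(W_0,W_1,W_\infty)=(0,2j,0)$. Then \eqref{vac0} and \eqref{halving} give $\la f,e^{L(-2)/2}\vac\ra=0$.

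(3) In the commutative algebra $V/C_2(V)$, the operator $L(-2)$ is multiplication by $\omega$. By (1) this algebra is generated as a $\C[\omega]$-module in weights at most $c/4$. By (2), $\omega^{c/4+1}=0$.
\end{proof}

\begin{rem}
The inclusion in (1) fails at $n=c/4$ for some $V$ of every central charge. In a lattice algebra $V_L$, the vector $e^\alpha$ lies outside $C_2(V_L)+L(-2)V_L$ when $\alpha$ is shortest in $\alpha+2L$ (compare \cite{GG}). Take $L=E_8^{c/8}$, and let each component of $\alpha$ have norm $4$. Then $e^\alpha$ has weight $c/4$.
\end{rem}

\section{Constructing a family from the low weight spaces}

When $V$ is not holomorphic, \eqref{identity} involves modules other than $V$, so it does not directly give generators of $V$. We use it instead to put all members of $\cS$ into one algebraic family.

A \emph{section} of $M^i_w$ is an element of $\prod_{V\in\cS}M^i_w$. Sections form a module over the algebra $\C^\cS$ of functions on $\cS$. For homogeneous sections $m_1,m_2,m_3$, the function
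\[\la m_3,\cY_\alpha(m_2,1)m_1\ra\in\C^\cS\]
is called a \emph{structure constant}.

\begin{prop}\label{forms}
There are a finitely generated subalgebra $R\subset\C^\cS$ and finitely generated $R$-modules $\cL^i_w$ of sections of $M^i_w$, with $\cL^0_0=R\vac$ and $\omega\in\cL^0_2$, such that:

(a) the identity of $M^i_w$ is a finite sum $\sum_l\la e^l,\cdot\,\ra e_l$ with $e^l\in\cL^{i'}_w$ and $e_l\in\cL^i_w$;

(b) the structure constants of elements of these modules lie in $R$, and so do their pairings.
\end{prop}

\begin{proof}
Put $N_0=2K+d+2$. For $w\le N_0$ choose bases of the spaces $M^i_w$, including $\vac$ and $\omega$, and let $\cL^i_w$ be their $R$-span. We generate $R$ by the following functions:
\begin{itemize}
\item the structure constants of these basis vectors, and the entries of the inverses of their Gram matrices;
\item the coordinates, in the bases $\cY_\alpha$, of the module vertex operators, of the adjoints of the $\cY_\alpha$, and of the intertwining operators defining the maps $\Phi_\nu,\Psi_\nu$.
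\end{itemize}
There are finitely many of them. Pairings and matrix coefficients of Virasoro operators are $R$-multiples of structure constants with $m_2=\vac$ or $\omega$. Both (a) and (b) hold in weights at most $N_0$.

The weights form a discrete set which is bounded below. Let $w>N_0$, and suppose that the modules have been defined, with (a) and (b), in all weights less than $w$. Write $\cL$ for their union. By (a), a section of weight less than $w$ belongs to $\cL$ if its pairings with $\cL$ lie in $R$. So below weight $w$, the set $\cL$ is closed under the Virasoro operators and under the components of the $\cY_\alpha$.

Define $\cL^i_w$ as the $R$-span of the sections of two kinds:
\begin{itemize}
\item[(I)] $L(-k)v$, with $k\ge1$ and $v\in\cL^i_{w-k}$;
\item[(II)] $\pi_w\cY_\beta(m,1)m'$, with $m,m'\in\cL$ and $\wt m+\wt m'<w/2+K$.
\end{itemize}
By Lemma \ref{lower} and the choice of $N_0$, two weights with sum less than $w/2+K$ are both less than $w$.

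To prove (a), use \eqref{identity}. By (a) in lower weights, the tensor $\sum\phi^*\otimes\phi$ there can be written using only elements of $\cL$. For $m,m'\in\cL$, formulas \eqref{theta} and \eqref{standard} express $\pi_w\Phi_\nu(m\otimes m')$ as an $R$-combination of sections
\[L(-2)^aL(-1)^b\,\pi_{w-2a-b}\,\cY_\beta(n,1)n',\]
where $n,n'\in\cL$ and $\wt n+\wt n'\le\wt m+\wt m'$. Such a section is of kind (II) if $a=b=0$, and of kind (I) otherwise. The same applies to $\Psi_\nu$. This proves (a).

We prove (b) by induction on the number $s$ of arguments of weight $w$, the other arguments having smaller weight. The case $s=0$ is known. Once the case $s=1$ is proved, the operators $L(j)$ with $j>0$ take the new modules into $\cL$. We may thus use this fact when $s\ge2$.

Suppose first that $m_1$ has weight $w$ and is of kind (II). The structure constant is then a coefficient of weight $w$ of $F^0$, for the four vectors $m',m,m_2,m_3$. Their weights add up to less than $5w/2+K$. Since $w>N_0$, condition \eqref{cutoffs} holds with $W_0=W_1=W_\infty=w$. By Proposition \ref{crossing} our function on $\cS$ is a $\C$-linear combination of coefficients of weight less than $w$. Insert (a) in that intermediate weight. Each coefficient becomes a sum of products of two structure constants, each having fewer than $s$ arguments of weight $w$. So it lies in $R$. If $m_2$ has weight $w$ and is of kind (II), the same argument applies, starting from $F^1$.

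If $m_1$ or $m_2$ has weight $w$ and is of kind (I), use the commutator and iterate formulas
\begin{align*}
\cY(m_2,1)L(-k)&=L(-k)\cY(m_2,1)-\sum_{j\ge0}\binom{1-k}{j}\cY(L(j-1)m_2,1),\\
\cY(L(-k)v,1)&=\sum_{j\ge0}(-1)^j\binom{1-k}{j}\bigl(L(-k-j)\cY(v,1)+(-1)^k\cY(v,1)L(j-1)\bigr).
\end{align*}
Operators on the left of $\cY$ act on $m_3$ and lower its weight. By the derivative property, $L(-1)$ on the second argument only multiplies a structure constant by a number. The term with $L(-1)m_1$ in the second formula is removed by the first formula with $k=1$. What remains is a combination of structure constants of elements of our modules, with fewer than $s$ arguments of weight $w$.

These cases cover everything except $s=1$ with $m_3$ of weight $w$. There we use
\[\la m_3,\cY_\alpha(m_2,1)m_1\ra=\la m_1,\cY_\alpha^\dagger(e^{L(1)}e^{\pi\ii L(0)}m_2,1)m_3\ra,\]
where the adjoint $\cY_\alpha^\dagger$ is an $R$-combination of basis operators. This moves $m_3$ to the first position, which has been treated.
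\end{proof}

By a \emph{family} over an affine variety $Z$, possibly reducible, we mean a vertex algebra $\cV=\bigoplus_{n\ge0}\cV_n$ over the coordinate ring of $Z$, with a conformal vector of constant central charge, such that each weight space $\cV_n$ is finitely generated and projective. Its fibre $\cV(y)$ at a point $y$ is a vertex operator algebra.

\begin{cor}\label{family}
There is a family $\cV$ over an affine variety whose fibres are simple, self-dual and of CFT type, and in which each $V\in\cS$ is the fibre at a point $y_V$.
\end{cor}

\begin{proof}
The algebra $R$ is reduced, and evaluation at $V$ defines a point $y_V$ of its spectrum. Put $\cV_n=\cL^0_n$. By (a) and (b), $\cV$ is closed under all products. Each $\cV_n$ is projective by the dual basis lemma, and the invariant form on it is perfect. Its rank is $\sum_l\la e^l,e_l\ra$, which is the constant $\dim V_n$. Evaluation maps $\cV(y_V)$ onto $V$ by (a), so it is an isomorphism. Every fibre is of CFT type and has a nondegenerate invariant form. A nonzero ideal therefore has a nonzero component of weight zero, and the fibre is simple.
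\end{proof}

\section{Boundedness for an arbitrary genus}

It remains to control the generators of the fibres. We first record a form of the usual reordering argument (compare \cite{GN}).

\begin{lem}\label{reorder}
Let $W=\bigoplus_{n\ge0}W_n$ be a graded vertex algebra generated by a graded subspace $E=\bigoplus_{n\le2N}E_n$ with $E_0=\C\vac$. Suppose that $E$ contains all products of weight at most $2N$ of its homogeneous elements. Suppose also that, for $N<n\le2N$, the space $E_n$ is spanned by vectors $a_{(-2)}b$ with $a,b\in E$. Then $W$ is strongly generated by $E_1,\dots,E_N$. In particular $W_0=\C\vac$.
\end{lem}

\begin{proof}
Let $G_t$ be the span of the monomials $a^1_{(n_1)}\cdots a^k_{(n_k)}\vac$, where $n_l\in\Z$, the $a^l$ lie in $E_1,\dots,E_N$, and $\sum\wt a^l\le t$. By the iterate formula, the modes of an element of $G_t$ take $G_s$ into $G_{s+t}$. Induction on $n$ gives $E_n\subset G_n$, so the $G_t$ exhaust $W$.

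A commutator of modes of $a^l$ and $a^m$ is a combination of modes of elements of $E$ of weight less than $\wt a^l+\wt a^m$. Hence the factors of a monomial in $G_t$ commute modulo $G_{t-1}$. A monomial with some $n_l\ge0$ thus lies in $G_{t-1}$. Induction on $t$ finishes the proof.
\end{proof}

\begin{prop}\label{open}
In Corollary \ref{family}, let $Z$ be an irreducible closed subvariety which is the closure of a set of points $y_V$. There are an integer $N$ and a nonempty open subset of $Z$ over which every fibre $W$ belongs to $\mathfrak S(c_0,r)$ and satisfies $W_n\subset C_2(W)$ for all $n>N$.
\end{prop}

\begin{proof}
Choose $y_V\in Z$, and $N\ge2$ with $V_n\subset C_2(V)$ for $n>N$. For fixed $n$, the condition $\cV(y)_n\subset C_2(\cV(y))$ is the surjectivity of a map of vector bundles, so it is open. It therefore holds at the generic point of $Z$ for every $n>N$. We need one open set for all $n$, and we adapt an argument of Dong and Zhang \cite{DZ} to find it.

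The algebraic closure of the function field of $Z$ is isomorphic to $\C$ as a field. Over it the generic fibre is a $C_2$-cofinite vertex operator algebra. Its Zhu algebra is finite dimensional, and the lowest weights of its irreducible modules are rational \cite{Mi}. Hence a nonzero polynomial $p$ with rational coefficients annihilates $\omega$ in the Zhu algebra. This is expressed by a finite identity
\begin{equation}\label{zhu}
p(\omega)=\sum_la^l\circ b^l
\end{equation}
over the function field, where $\circ$ is the product whose values span Zhu's ideal \cite{Z}.

Choose $N_1\ge2N$ larger than the real roots of $p$ and the weights occurring in \eqref{zhu}. Shrink $Z$ so that \eqref{zhu} specializes at every point, and so that $\cV(y)_n\subset C_2(\cV(y))$ for $N<n\le N_1$.

Let $W$ be a fibre, and let $W^\circ$ be the subalgebra generated in weights at most $N$. Then $W^\circ$ contains all vectors of weight at most $N_1$, so \eqref{zhu} holds in $W^\circ$. If the $W^\circ$-module $W/W^\circ$ were nonzero, its lowest weight would be a root of $p$ exceeding $N_1$. Thus $W=W^\circ$. By Lemma \ref{reorder}, the commutative algebra $W/C_2(W)$ is generated in weights at most $N$. It vanishes in weights $N+1,\dots,2N$, and hence in all weights above $N$.

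We turn to rationality. Let $A_k(y)$ be the quotient of $\bigoplus_{n\le k}\cV(y)_n$ by the span of the $a\circ b$ with $\wt a+\wt b<k$. The top weight term of $a\circ b$ is $a_{(-2)}b$. So the maps $A_k(y)\to A_{k+1}(y)$ are onto for $k\ge N$, and their limit is the Zhu algebra of $\cV(y)$.

Choose $k\ge2N$ at which the generic dimension has reached its final value $e$. Shrink $Z$ so that the $A_k(y)$ form a vector bundle of rank $e$. By semicontinuity $\dim A_l(y)\ge e$ for all $l\ge k$, so this bundle consists of the Zhu algebras. Their multiplication varies algebraically, since it can be computed on representatives of weight at most $N$.

Nondegeneracy of the trace form is an open condition, and the dimension of the centre is generically constant. The points $y_V$ are dense. After shrinking once more, all these Zhu algebras are therefore semisimple with at most $r$ simple modules. A simple, self-dual, $C_2$-cofinite vertex operator algebra of CFT type with semisimple Zhu algebra is rational \cite[Main Theorem 3]{M2}.
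\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Fix $c_0$ and $r$.

(1) There are finitely many families over irreducible affine varieties whose fibres are, up to isomorphism, exactly the members of $\mathfrak S(c_0,r)$.

(2) There is an integer $N\ge2$ such that $V_n\subset C_2(V)$ for all $V\in\mathfrak S(c_0,r)$ and all $n>N$. In particular, $\dim V/C_2(V)$ is bounded, and $V$ has a set of strong generators of bounded size and bounded weights.

(3) Each $V\in\mathfrak S(c_0,r)$ is determined among the members of this set by its truncation: the graded space $\bigoplus_{n\le2N}V_n$ with the vectors $\vac,\omega$ and the products of weight at most $2N$.
\end{thm}

\begin{proof}
For (1) and (2) it suffices to treat one of the finitely many sets $\cS$. Apply Proposition \ref{open} to each irreducible component of the closure of $\{y_V\}$, taking the open subsets to be affine. The points $y_V$ not yet covered have a strictly smaller closure, and we repeat the step with them. The process ends because the variety is Noetherian. This gives (1), and the largest of the finitely many integers $N$ gives the inclusion in (2). The rest of (2) follows from Theorem \ref{characters}.

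For (3), let $E\subset V\oplus\tilde V$ be the graph of an isomorphism of truncations, and let $W$ be the vertex subalgebra which it generates. By (2) both projections of $W$ are onto. By Lemma \ref{reorder}, $W_0=\C(\vac,\vac)$. The kernel of either projection is thus a proper ideal of the other algebra, and so it is zero. Hence $W$ is the graph of an isomorphism.
\end{proof}

Call $V$ \emph{rigid} if each first-order deformation of it is trivial. A first-order deformation is a vertex operator algebra over $\C[\epsilon]/(\epsilon^2)$, with free weight spaces, which reduces to $V$ modulo $\epsilon$. See \cite{H3} for the cohomological description of deformations.

\begin{cor}\label{rigid}
The set $\mathfrak S(c_0,r)$ has only finitely many rigid members, and it is either finite or uncountable. Every genus is finite if and only if there are only countably many isomorphism classes of strongly rational vertex operator algebras.
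\end{cor}

\begin{proof}
Let $Z$ be an irreducible subvariety of the base of one of our families. We find a nonempty open subset of $Z$ over which either all fibres are isomorphic, or there are uncountably many isomorphism classes and no fibre is rigid. The first two assertions then follow by Noetherian induction.

Shrink $Z$ so that it is smooth and the $\cV_n$ with $n\le2N$ are free. The truncations define a morphism $\mu$ from $Z$ to a finite dimensional representation of $G=\prod_{n\le2N}GL(V_n)$. By Theorem \ref{main}(3), two fibres are isomorphic exactly when their images lie in one orbit. Let $X$ be the closure of $G\mu(Z)$, which is irreducible. Shrink $Z$ again so that all orbits $G\mu(y)$ have the same dimension $e$, and so that the differential of $G\times Z\to X$ has rank $\dim X$ everywhere. The latter is possible by generic smoothness and equivariance.

If $e=\dim X$, each of these orbits is open in $X$, so there is only one. If $e<\dim X$, there are uncountably many. Moreover, at each $y$ some tangent vector of $Z$ is then sent outside the tangent space of the orbit. It defines a nontrivial first-order deformation of $\cV(y)$.

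Finally, there are countably many genera by \cite{BNRW} and the rationality of $c$. If all are finite, their union is countable. Conversely, if the union is countable, then each $\mathfrak S(c_0,r)$ is finite, and so is each genus.
\end{proof}

\end{document}
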